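\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[boxed]{algorithm2e}
\setlist[enumerate]{label=(\alph*)}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}

\title{Fixed points of Lloyd's $k$-means method, discontinuous equations,\\ and the complexity of solving them}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
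\maketitle

\begin{abstract}
We determine the complexity of finding a fixed point of Lloyd's $k$-means method with $k$ nonempty clusters. For $n$ unweighted points, such a clustering can be computed in strongly polynomial time, even if $k$ and the dimension are part of the input. Hence, this problem is not PLS-complete unless all of PLS can be solved in polynomial time. For points with binary encoded weights, the problem is PLS-complete for every fixed $k\ge2$. The hardness proof passes through a system of discontinuous equations and uses the jumps to remove unwanted solutions. It also shows that finding a Mordukhovich-stationary point of a strongly convex quadratic function subject to complementarity constraints is PLS-hard.
\end{abstract}

\section{Introduction}

This paper is concerned with the \emph{$k$-means problem}
\begin{equation}\label{eq:KM}\tag{KM}
\begin{aligned}
\min_{\cA}\quad&\Phi(\cA):=\sum_{A\in\cA}\sum_{x\in A}w(x)\,\norm{x-c(A)}^2\\
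\text{s.t.}\quad&\cA\text{ is a partition of $X$ into $k$ nonempty sets.}
\end{aligned}
\end{equation}
Here, $X\subset\Q^d$ consists of $n\ge k$ points, the weights $w(x)$ are positive integers, and $c(A)$ is the weighted centroid of $A$. The data are \emph{unweighted} if $w\equiv1$. Since \eqref{eq:KM} is NP-hard already for $k=2$, see \cite{ADHP}, it is usually treated by Lloyd's method \cite{Lloyd}, which alternately assigns each point to a nearest centroid and recomputes the centroids. The method stops at a \emph{stable} clustering, in which no point is closer to another centroid than to its own.

Much is known about the path which Lloyd's method takes. Superpolynomial lower bounds on its length are given in \cite{AV}, exponential ones in the plane in \cite{Vattani}, and a polynomial bound in the smoothed model in \cite{AMR}. Roughgarden and Wang \cite{RW} proved that predicting the output for a given initialization is PSPACE-complete. None of these results tells how hard it is to find \emph{some} stable clustering by an arbitrary algorithm. This task belongs to the class PLS of polynomial local search problems from \cite{JPY}. The question whether it is PLS-complete goes back to \cite{RW} and, to the best of our knowledge, has remained open. The closest result we know is due to Manthey, Morawietz, van Rhijn, and Sommer \cite{MMRS}. They showed that it is PLS-complete, for $k=2$, to find a clustering which cannot be improved by moving a single point, i.e., a local optimum of the Hartigan--Wong method. Such clusterings are stable, but the converse fails, see \cite{TV}. Thus, their hardness result does not transfer to Lloyd's method.

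We answer the question for both unweighted and weighted data, and the answers differ.
\begin{enumerate}
\item For unweighted data, a stable clustering can be found with $O(n^4kd\log n)$ arithmetic operations on numbers of polynomial size. The running time stays polynomial for polynomially bounded weights, see Theorem~\ref{thm:algorithm}.
\item For binary encoded weights, finding a stable clustering is PLS-complete for every fixed $k\ge2$, see Theorem~\ref{thm:kmeans}.
\end{enumerate}
Neither statement depends on how ties are broken.

Harder, Mehlitz, and Wachsmuth \cite{HMW} express Mordukhovich-stationarity (M-stationarity) for mathematical programs with complementarity constraints (MPCCs) by a square system of \emph{discontinuous} equations, for which Newton's method becomes an active set strategy. Lloyd's method is a Newton method of this type, see Remark~\ref{rem:newton}. In \cite{HMW}, the reformulation yields fast local convergence. Our concern is hardness: we design a discontinuous system whose only solutions encode local optima of a Boolean circuit, and we then realize this system as an M-stationarity system and as a clustering problem. The discontinuity is essential here. If the jumps are filled in, one obtains Clarke-stationarity, and the problem falls into the presumably smaller class $\mathrm{PPAD}\cap\mathrm{PLS}$.

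Section~\ref{sec:prelim} collects basic facts on clusterings and on PLS. In Section~\ref{sec:DE}, we introduce the discontinuous model equation and prove that it is PLS-complete. This result is carried over to weighted instances of \eqref{eq:KM} in Section~\ref{sec:weighted}. The polynomial algorithm is the subject of Section~\ref{sec:algorithm}, which does not depend on Sections~\ref{sec:DE} and~\ref{sec:weighted}. Section~\ref{sec:conclusion} lists some remaining questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $\norm{\cdot}$ for the Euclidean norm and the spectral norm, $\Id$ for the identity matrix, $\mathbf 1$ for the all-ones vector, $e_1$ for the first unit vector, and $\chi_F$ for the $\{0,1\}$-valued indicator of a set $F$. Bit strings are identified with integers, the most significant digit coming first. The Heaviside map is
\[
H(u):=\begin{cases}\{0\}&\text{if }u<0,\\ \{0,1\}&\text{if }u=0,\\ \{1\}&\text{if }u>0,\end{cases}
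\]
and it acts componentwise on vectors. Its graph is closed, but the jump is not filled in. A \emph{step function} is a finite Minkowski sum $\varphi(u)=\sum_jh_jH(u-\theta_j)$ with rational heights $h_j>0$ and distinct rational thresholds $\theta_j$. It is encoded by listing these numbers.

\subsection{Stable clusterings}

Feasible points of \eqref{eq:KM} are called \emph{clusterings}. For nonempty $A\subset X$, we set
\[
w(A):=\sum_{x\in A}w(x),\qquad c(A):=\frac1{w(A)}\sum_{x\in A}w(x)\,x.
\]

\begin{definition}\label{def:stable}
A clustering $\cA$ is \emph{stable} if $\norm{x-c(A)}\le\norm{x-c(B)}$ holds for all distinct $A,B\in\cA$ and all $x\in A$. It is \emph{strictly stable} if all these inequalities are strict.
\end{definition}

Clusters have to be nonempty, since otherwise one could put all points into a single cluster.

\begin{remark}\label{rem:newton}
Given centers $c=(c_1,\dots,c_k)$, let $A_j(c)$ be the set of points whose nearest center is $c_j$, with some rule for ties. The map with components $\sum_{x\in A_j(c)}w(x)(c_j-x)$ is piecewise affine and discontinuous. If all sets $A_j(c)$ are nonempty, a Newton step for its current affine piece replaces $c_j$ by $c(A_j(c))$. This is a step of Lloyd's method, as observed in \cite{BB}. Each fixed point with nonempty clusters gives a stable clustering, and each strictly stable clustering gives a fixed point for every rule. We prove hardness for stable clusterings, whereas our algorithm returns strictly stable ones.
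\end{remark}

For disjoint nonempty sets $A,B\subset X$, let
\[
\Delta(A,B):=\frac{w(A)\,w(B)}{w(A)+w(B)}\,\norm{c(A)-c(B)}^2 .
\]
The first two statements below are classical, see, e.g., \cite{TV}.

\begin{lemma}\label{lem:moves}
Let $A,B$ be distinct sets of a partition of $X$, and let $x\in A$.
\begin{enumerate}
\item Merging $A$ and $B$ increases $\Phi$ by $\Delta(A,B)$.
\item If $A\ne\{x\}$, then splitting $A$ into $A\setminus\{x\}$ and $\{x\}$ decreases $\Phi$ by
\[
\frac{w(x)\,w(A)}{w(A)-w(x)}\,\norm{x-c(A)}^2 .
\]
\item If $\norm{x-c(B)}\le\norm{x-c(A)}$ and $c(A)\ne c(B)$, then $A\neq\{x\}$, and moving $x$ from $A$ to $B$ decreases $\Phi$ by at least $4\,w(x)^2\,w(X)^{-2}\Delta(A,B)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replacing $c(A)$ by a point $y$ increases the contribution of $A$ to $\Phi$ by $w(A)\norm{y-c(A)}^2$. Applying this to $A$ and $B$ with $y=c(A\cup B)$ gives (a). Let $\alpha:=w(A)$, $\beta:=w(B)$, and $\kappa:=w(x)$. Statement (b) follows from (a) and
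\[
x-c(A)=\frac{\alpha-\kappa}{\alpha}\bigl(x-c(A\setminus\{x\})\bigr).
\]
In (c), put $\delta:=\norm{c(A)-c(B)}$. The triangle inequality gives $\norm{x-c(A)}\ge\delta/2>0$, so that $A\ne\{x\}$. By (a) and (b), the decrease equals
\[
\frac{\kappa\alpha}{\alpha-\kappa}\norm{x-c(A)}^2-\frac{\kappa\beta}{\beta+\kappa}\norm{x-c(B)}^2
\ge\frac{\kappa^2\delta^2}{4}\Bigl(\frac1{\alpha-\kappa}+\frac1{\beta+\kappa}\Bigr)
\ge\frac{\kappa^2\delta^2}{\alpha+\beta}.
\]
It remains to use $\Delta(A,B)\le(\alpha+\beta)\delta^2/4$ and $\alpha+\beta\le w(X)$.
\end{proof}

\subsection{Polynomial local search}

A search problem \emph{reduces} to a second one if, in polynomial time, each of its instances can be mapped to an instance of the second problem, and every solution of the latter instance can be mapped back to a solution of the former. The class PLS consists of the total NP search problems which reduce to the following one, see \cite{JPY,FGHS1}.

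\begin{definition}
In the problem \textsc{LocalOpt}, Boolean circuits $S,V\colon\{0,1\}^m\to\{0,1\}^m$ with gates of fan-in at most two are given. The task is to find $y\in\{0,1\}^m$ with $V(S(y))\le V(y)$.
\end{definition}

A problem is \emph{PLS-hard} if \textsc{LocalOpt} reduces to it, and \emph{PLS-complete} if it also belongs to PLS. For membership, it suffices to have candidates of polynomial size, an initial candidate, a rational objective, and a procedure which strictly improves each candidate that is not a solution, all computable in polynomial time. (Distinct objective values of polynomial size stay distinct after suitable scaling and rounding to integers.) By Lemma~\ref{lem:moves}(c), finding a stable clustering is in PLS.

\section{M-stationarity and a discontinuous model equation}\label{sec:DE}

\subsection{Preliminary considerations}

Our model problem is to find a solution $s\in\{0,1\}^p$ of
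\begin{equation}\label{eq:DE}\tag{DE}
s\in H(Ws-b),
\end{equation}
where $W\in\Z^{p\times p}$ is symmetric and \emph{positive definite} and $b\in\Z^p$. If $s\in\{0,1\}^p$ violates the $i$th condition, then flipping $s_i$ increases $\frac12s^\top Ws-b^\top s$ by $\abs{(Ws-b)_i}+W_{ii}/2$. Hence, \eqref{eq:DE} is solvable and belongs to PLS.

Let us identify \eqref{eq:DE} as an M-stationarity system. A feasible point of the MPCC
\begin{equation}\label{eq:MPCC}
\min_{\xi,\eta\in\R^p}\ f(\xi,\eta)\quad\text{s.t.}\quad 0\le\xi\perp\eta\ge0
\end{equation}
is M-stationary if the multipliers $\mu:=-\nabla_\xi f(\xi,\eta)$ and $\nu:=-\nabla_\eta f(\xi,\eta)$ satisfy
\begin{equation}\label{eq:Mstat}
\xi_i\mu_i=0,\qquad\eta_i\nu_i=0,\qquad\mu_i\nu_i=0\ \lor\ (\mu_i<0\land\nu_i<0)
\end{equation}
for all $i$. Replacing the last condition by $\mu_i\nu_i\ge0$ gives Clarke-stationarity (C-stationarity).

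\begin{lemma}\label{lem:MPCC}
For an instance of \eqref{eq:DE}, let $\kappa:=1/\operatorname{trace}W$ and
\[
f(\xi,\eta):=\tfrac12(\xi-\eta+b)^\top W^{-1}(\xi-\eta+b)-\mathbf 1^\top\xi+\kappa\,\xi^\top\eta .
\]
Then $f$ is strongly convex. A feasible point of \eqref{eq:MPCC} is M-stationary if and only if $s:=W^{-1}(\xi-\eta+b)$ solves \eqref{eq:DE}.
\end{lemma}

\begin{proof}
Since $W^{-1}\succeq\kappa\,\Id$, the quadratic form of the Hessian is bounded from below by $\kappa\norm{\xi-\eta}^2+2\kappa\,\xi^\top\eta=\kappa(\norm\xi^2+\norm\eta^2)$. We have $Ws-b=\xi-\eta$, $\mu=\mathbf 1-s-\kappa\eta$, and $\nu=s-\kappa\xi$. Thus, \eqref{eq:Mstat} means $s_i=1$ if $\xi_i>0$, and $s_i=0$ if $\eta_i>0$. If $\xi_i=\eta_i=0$, then $\mu_i+\nu_i=1$, and \eqref{eq:Mstat} becomes $s_i(1-s_i)=0$.
\end{proof}

The same calculation shows that C-stationarity corresponds to replacing $H(0)$ by $[0,1]$.

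\begin{example}\label{ex:scalar}
For $p=1$, $W=2$, and $b=1$, the solutions of \eqref{eq:DE} are $0$ and $1$. Between them lies $s=1/2$, which is C-stationary but not M-stationary.
\end{example}

For symmetric $W$ with zero diagonal, problems of the form \eqref{eq:DE} are known to be PLS-complete, see \cite{SY}. The difficulty in our setting is definiteness. It forces $W_{ij}^2\le W_{ii}W_{jj}$, so variables support their own current values, and this creates additional solutions. We will offset the effect by splitting variables into many small steps. The next lemma permits this.

\begin{lemma}\label{lem:steps}
Let step functions $\varphi_1,\dots,\varphi_T$, matrices $B,D\in\Q^{T\times T}$, and $q\in\Q^T$ be given. Assume that $D$ is diagonal with positive diagonal entries and that $DB$ is symmetric and positive semidefinite. Then the problem of finding $z\in\R^T$ with
\begin{equation}\label{eq:network}
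z_i\in\varphi_i(u_i)\quad(i=1,\dots,T),\qquad u=Bz+q,
\end{equation}
reduces to \eqref{eq:DE}.
\end{lemma}

\begin{proof}
Write $\varphi_i(u)=\sum_jh_{ij}H(u-\theta_{ij})$. We introduce one variable $s_{ij}$ per step and define the matrix $J$ by $(Js)_i:=\sum_jh_{ij}s_{ij}$. Let $W':=J^\top DBJ$ and $b'_{ij}:=D_{ii}h_{ij}(\theta_{ij}-q_i)$. Then $W'$ is symmetric and positive semidefinite, and
\[
(W's-b')_{ij}=D_{ii}\,h_{ij}\bigl((BJs+q)_i-\theta_{ij}\bigr).
\]
Hence, $s\in H(W's-b')$ implies that $z:=Js$ solves \eqref{eq:network}. After multiplication by a common denominator, $W'$ and $b'$ are integral. We set $W:=2W'+\Id$ and $b:=2b'$. A solution $s$ of \eqref{eq:DE} satisfies $(W's-b')_{ij}\le0$ if $s_{ij}=0$, and $(W's-b')_{ij}\ge-1/2$ if $s_{ij}=1$. By integrality, $s\in H(W's-b')$.
\end{proof}

\subsection{A register for computations of a circuit}\label{sec:register}

Fix an instance $(S,V)$ of \textsc{LocalOpt}. We construct a system which is either almost zero or stores a correct computation of $V$. An exponentially small input which points to an admissible computation will exclude the first alternative.

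We encode computations as in \cite{FGLSS}. Let $V$ have $G$ nodes, counting inputs and gates. For a node $v$, the \emph{group} $I_v$ consists of all assignments of bits to $v$ and its direct predecessors which respect the gate at $v$. For an input node, both values are permitted. Thus, $1\le\abs{I_v}\le4$. Let $I$ be the disjoint union of the groups, and let $N:=\abs I\ge G$. Two elements $i,j\in I$ \emph{conflict}, written $i\sim j$, if they assign different values to some node. In particular, distinct elements of one group conflict. A \emph{transversal} is a conflict-free subset of $I$ with one element from each group. The transversals are exactly the sets $P(y)$, $y\in\{0,1\}^m$, which record the evaluation of $V$ at $y$.

For $z\in\R^I$, we abbreviate $t_v:=\sum_{i\in I_v}z_i$ and $t:=\sum_{i\in I}z_i$. We define a symmetric matrix $E$ by
\begin{equation}\label{eq:E}
(Ez)_i:=t_v-\frac tG+\sum_{j\sim i}z_j\qquad(i\in I_v).
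\end{equation}
Its entries have modulus at most $2$, so $\norm E\le2N$. The associated quadratic form
\begin{equation}\label{eq:form}
z^\top Ez=\sum_v\Bigl(t_v-\frac tG\Bigr)^2+\sum_{i\in I}\sum_{j\sim i}z_iz_j
\end{equation}
is a variant of the one of Motzkin and Straus \cite{MS}. Summation of \eqref{eq:E} shows
\begin{equation}\label{eq:flat}
\sum_{i\in Q}(Ez)_i=0\qquad\text{if $Q$ is a transversal and $z$ vanishes outside $Q$.}
\end{equation}

Next, we choose the step function. Let
\begin{equation}\label{eq:constants}
\gamma:=2^{-14}N^{-3},\qquad\Lambda:=2N/\gamma,\qquad K:=\Lambda^2,\qquad\eps:=\tau/K,
\end{equation}
where the rational number $\tau\in(0,\frac1{4N}]$ will be fixed later. We set $\theta_j:=j\eps$ for $0\le j\le K$ and $\theta_j:=(1+\gamma)^{j-K}\tau$ for $j>K$. Let $R$ be the least index with $\theta_R\ge1$. With
\[
\zeta_j:=\theta_{j+1}\quad(-1\le j<K),\qquad\zeta_j:=\theta_{j+2}\quad(K\le j\le R),
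\]
we define
\[
\varphi(u):=\sum_{j=0}^R(\zeta_j-\zeta_{j-1})\,H(u-\theta_j).
\]
This function rounds up on $[0,\tau]$, amplifies slightly beyond $\tau$, and finally saturates. Since $R\le K+1+2\gamma^{-1}\ln(1/\tau)$, its encoding length is polynomial in $N$ and in the encoding length of $\tau$.

\begin{lemma}\label{lem:phi}
Let $z\in\varphi(u)$. Then $0\le z\le2$, and the following implications hold:
\begin{subequations}
\begin{align}
z>0&\quad\Rightarrow\quad u\ge0,\label{eq:phi_a}\\
0<z\le\tau&\quad\Rightarrow\quad z-u\le\eps,\label{eq:phi_b}\\
z>\tau&\quad\Rightarrow\quad z-u\le2\gamma z,\label{eq:phi_c}\\
z<1&\quad\Rightarrow\quad z-u\ge0,\label{eq:phi_d}\\
\tau<z<1&\quad\Rightarrow\quad z-u\ge\gamma\tau.\label{eq:phi_e}
\end{align}
\end{subequations}
\end{lemma}

\begin{proof}
We have $z=\zeta_j$ for some $j\in\{-1,\dots,R\}$, where $u\ge\theta_j$ if $j\ge0$, and $u\le\theta_{j+1}$ if $j<R$. Moreover, $\zeta_{-1}=0$, $\zeta_{K-1}=\tau$, and $1\le\zeta_R\le(1+\gamma)^3\le2$. This gives the bounds on $z$ as well as \eqref{eq:phi_a}, \eqref{eq:phi_b}, and \eqref{eq:phi_d}. For $j\ge K$, we get $u\ge(1+\gamma)^{-2}z\ge(1-2\gamma)z$. For $K\le j<R$, we get $z-u\ge\theta_{j+2}-\theta_{j+1}\ge\gamma\tau$.
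\end{proof}

The following lemma is the core of the reduction. In it, $P$ is a proposed computation, $F$ is a set of forbidden assignments, and $\beta$ is a perturbation which will be caused by reading the register.

\begin{lemma}\label{lem:register}
Let $P$ be a transversal and $F\subset I$. Set $\pi_i:=\eps$ for $i\in P$ and $\pi_i:=-\Lambda\eps$ for $i\notin P$. Suppose that $z,u,\beta\in\R^I$ satisfy, for all $i\in I$,
\begin{subequations}
\begin{gather}
z_i\in\varphi(u_i),\qquad u_i=z_i-\frac{(Ez)_i}{4N}+\pi_i-5\chi_F(i)+\beta_i,\label{eq:register}\\
0\le\beta_i\le\gamma z_i,\qquad z_i\le\tau\ \Rightarrow\ \beta_i=0.\label{eq:beta}
\end{gather}
\end{subequations}
Then one of the following alternatives holds.
\begin{enumerate}
\item We have $z_i\le\tau$ for all $i\in I$, and $P\cap F\ne\emptyset$.
\item There is a transversal $Q$ with $Q\cap F=\emptyset$ such that $z_i\ge\frac1{2N}$ for $i\in Q$ and $z_i=0$ for $i\notin Q$.
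\end{enumerate}
\end{lemma}

\begin{proof}
From $0\le z_i\le2$, we obtain $(Ez)_i\ge-t\ge-2N$. For $i\in F$, this gives $u_i\le2+\frac12+\eps-5+2\gamma<0$. By \eqref{eq:phi_a}, $z$ vanishes on $F$. With $r:=z-u$, we can rewrite \eqref{eq:register} outside $F$ as
\begin{equation}\label{eq:balance}
\frac{(Ez)_i}{4N}=r_i+\pi_i+\beta_i\qquad(i\notin F).
\end{equation}

\emph{Case 1}, $\max_iz_i>\tau$: We have $t>K\eps$ and, hence, $2\eps\le\gamma t$. If $z_i>0$, then \eqref{eq:phi_b}, \eqref{eq:phi_c}, and \eqref{eq:beta} bound the right-hand side of \eqref{eq:balance} by $2\eps+3\gamma z_i\le4\gamma t$. Therefore,
\begin{equation}\label{eq:support}
z_i>0\quad\Rightarrow\quad(Ez)_i\le16N\gamma\,t=\frac{t}{(32N)^2}.
\end{equation}
Multiplying by $z_i$ and summing, we find $z^\top Ez\le t^2/(32N)^2$. All terms in \eqref{eq:form} are nonnegative, so
\begin{equation}\label{eq:terms}
\Bigl|t_v-\frac tG\Bigr|\le\frac t{32N}\quad\text{for all }v,\qquad z_iz_j\le\frac{t^2}{(32N)^2}\quad\text{for all }i\sim j.
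\end{equation}
In particular, $t_v\ge t/(2N)$. Choose from each group one index at which $z$ is largest, and let $Q$ be the set of these indices. Then $z_i\ge t/(8N)$ on $Q$, and \eqref{eq:terms} shows that $Q$ is a transversal. Every $j\notin Q$ conflicts with the element of $Q$ in its own group. Consequently,
\[
(Ez)_j\ge-\frac t{32N}+\frac t{8N}>\frac t{(32N)^2},
\]
and \eqref{eq:support} forces $z_j=0$. Thus, the support of $z$ is exactly $Q$. It follows that $Q\cap F=\emptyset$ and that $z_i\ge t/(2N)$ on $Q$.

It remains to prove $t\ge1$. We sum \eqref{eq:balance} over $Q$ and use \eqref{eq:flat} and \eqref{eq:constants} to get
\begin{equation}\label{eq:gap}
\sum_{i\in Q}r_i=-\sum_{i\in Q}(\pi_i+\beta_i)\le N\Lambda\eps=\frac{\gamma\tau}2 .
\end{equation}
If all $z_i$ were smaller than $1$, then all $r_i$ would be nonnegative by \eqref{eq:phi_d}. Moreover, an index with $z_i>\tau$ belongs to $Q$ and would satisfy $r_i\ge\gamma\tau$ by \eqref{eq:phi_e}. This contradicts \eqref{eq:gap}. Hence, $t\ge1$, and (b) holds.

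\emph{Case 2}, $\max_iz_i\le\tau$: Now $\beta=0$ and $t\le NK\eps$. By \eqref{eq:phi_b} and \eqref{eq:balance}, we have $(Ez)_i\le4N(\eps+\pi_i)\le8N\eps$ whenever $z_i>0$. This gives
\[
z^\top Ez\le8N\eps\,t\le8N^2\Lambda^2\eps^2 .
\]
Assume that $z_j>0$ for some $j\in I_v\setminus P$. Then $t_v-t/G\le(Ez)_j\le-4N(\Lambda-1)\eps$, and \eqref{eq:form} yields $z^\top Ez\ge16N^2(\Lambda-1)^2\eps^2$. As $\Lambda\ge4$, the two bounds are incompatible. Thus, $z$ vanishes outside $P$. If $P\cap F$ were empty, then \eqref{eq:flat}, \eqref{eq:balance}, and \eqref{eq:phi_d} would give $0=\sum_{i\in P}(r_i+\eps)\ge G\eps>0$. Hence, (a) holds.
\end{proof}

\begin{remark}
The proof depends on the jump of $\varphi$ at $\tau$. If this jump were filled in, then $r_i$ could take every value in $[0,2\gamma\tau]$ at $u_i=\tau$, and \eqref{eq:gap} would give no contradiction. Intermediate solutions as in Example~\ref{ex:scalar}, far too small to be read, could then occur.
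\end{remark}

\subsection{Complexity of the model equation}

We now use one register for each binary digit of $V$. Evaluating circuits by means of geometrically decreasing weights is a standard device, see \cite{SY}. Keeping the digits of the objective in the heavy part of a construction is reminiscent of \cite{SV}.

\begin{theorem}\label{thm:DE}
Solving \eqref{eq:DE} with a symmetric positive definite matrix $W$ is PLS-complete.
\end{theorem}

\begin{proof}
Membership was noted above. By Lemma~\ref{lem:steps}, it suffices to reduce \textsc{LocalOpt} to a system \eqref{eq:network}.

\emph{Step 1: the variables.} A \emph{register} is a block of $N$ variables, indexed by $I$, with step function $\varphi$. A \emph{gate} is a block consisting of one variable with step function $H$. Each gate has a \emph{signal}, which is an affine function of variables in earlier blocks. A \emph{NOR gate} has a possibly empty set of earlier gates as its inputs, and its signal is $2$ minus $5$ times the sum of these inputs. The \emph{reader} of a register variable $z_i$ is a gate with signal $20Nz_i-8$.

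We use $m$ registers and one reader for each register variable. Arbitrary values of the readers determine the following objects.
\begin{itemize}
\item The bit $\sigma_l$ is the disjunction of the readers of register $l$, and $\sigma:=(\sigma_1,\dots,\sigma_m)$.
\item The $j$th bit of $y^l\in\{0,1\}^m$ is the value of the reader, in register $l$, of that element of the group of the $j$th input node which assigns the value $1$.
\item We set $y:=y^l$ for the largest $l$ with $\sigma_l=1$, and $y:=0$ if there is none. Further, $P:=P(S(y))$.
\item The set $F_l\subset I$ consists of all elements which assign $0$ to the $l$th output node of $V$ or assign $1-\sigma_j$ to the $j$th output node for some $j<l$.
\end{itemize}
Thus, for all $y'\in\{0,1\}^m$,
\begin{equation}\label{eq:prefix}
P(y')\cap F_l=\emptyset\quad\Leftrightarrow\quad V(y')\text{ begins with the digits }\sigma_1,\dots,\sigma_{l-1},1 .
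\end{equation}
The blocks are ordered as follows. For $l=1,\dots,m$, we list a circuit of NOR gates which computes the bits $\chi_{F_l}(i)$ from the readers of the registers $1,\dots,l-1$, then register $l$, and then its readers. At the end, we list a circuit of NOR gates which computes the bits $\chi_P(i)$ from all readers. All circuits are listed in topological order and can be built in polynomial time. Let $T$ be the total number of variables. It does not depend on $\tau$, so we may now fix
\[
\lambda:=(80NT)^2/\gamma,\qquad\tau:=\lambda^{-T-1}.
\]

\emph{Step 2: the matrix.} Variable $i$ of register $l$ receives the signal
\[
-\Lambda\eps+(\Lambda+1)\,\eps\,g_i-5g_{l,i},
\]
where $g_i$ and $g_{l,i}$ are the gates which compute $\chi_P(i)$ and $\chi_{F_l}(i)$. We write the vector of all signals as $Cz+q$. Let $B_0$ be block diagonal, with block $1$ for a gate and block $\Id-E/(4N)$ for a register. Then $B_0\succeq\frac12\Id$. Let $D$ be the diagonal matrix which equals $\lambda^{-j}$ on the $j$th block, and put
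\[
B:=B_0+C+D^{-1}C^\top D .
\]
The matrix $DB=DB_0+DC+C^\top D$ is symmetric.

There are two kinds of nonzero entries $C_{ij}$. Either $j$ lies in an earlier block than $i$, in which case $\abs{C_{ij}}\le20N$ and $D_{ii}/D_{jj}\le1/\lambda$. Or $j$ is one of the gates for $\chi_P$ and $i$ is a register variable, in which case $C_{ij}=(\Lambda+1)\eps\le\tau$ and $D_{ii}/D_{jj}\le\lambda^T$. In both cases,
\begin{equation}\label{eq:entries}
\abs{C_{ij}}\,\frac{D_{ii}}{D_{jj}}\le\frac{20N}{\lambda},\qquad
\abs{C_{ij}}\Bigl(\frac{D_{ii}}{D_{jj}}\Bigr)^{1/2}\le\frac{20N}{\sqrt\lambda}.
\end{equation}
By the second estimate, $\tilde C:=D^{1/2}CD^{-1/2}$ satisfies $\norm{\tilde C}\le20NT/\sqrt\lambda<1/4$. Hence,
\[
D^{-1/2}(DB)D^{-1/2}=B_0+\tilde C+\tilde C^\top
\]
is positive definite, and Lemma~\ref{lem:steps} applies. All data have polynomial encoding length.

\emph{Step 3: gates and registers in a solution.} Let $z$ solve \eqref{eq:network}. All variables lie in $[0,2]$. By the first estimate in \eqref{eq:entries}, each component of $D^{-1}C^\top Dz$ has modulus at most $40NT/\lambda\le1$. For a gate, the argument of $H$ is the sum of such a component, its own value, and its signal. Thus, the gate equals $1$ if its signal is at least $2$, and it equals $0$ if its signal is at most $-3$. Consequently, all NOR gates compute correctly. The reader of a register variable $z_i$ equals $1$ if $z_i\ge\frac1{2N}$, and it equals $0$ if $z_i\le\frac1{4N}$.

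Let $\sigma$, $y^l$, $y$, $P$, and $F_l$ be determined by the readers in $z$. A register variable $z_i$ enters no signal except that of its reader. Hence, the corresponding component $\beta_i$ of $D^{-1}C^\top Dz$ vanishes unless this reader equals $1$. In the latter case, $z_i>\frac1{4N}\ge\tau$ and
\[
0\le\beta_i\le\frac{20N}{\lambda}\le\frac{\gamma}{4N}\le\gamma z_i .
\]
Therefore, register $l$ satisfies \eqref{eq:register} and \eqref{eq:beta} with $F=F_l$. In alternative (a) of Lemma~\ref{lem:register}, all its readers vanish. In alternative (b), they form the indicator of $Q$, so $Q=P(y^l)$. We conclude
\begin{equation}\label{eq:digits}
\sigma_l=0\ \Rightarrow\ P(S(y))\cap F_l\ne\emptyset,\qquad
\sigma_l=1\ \Rightarrow\ P(y^l)\cap F_l=\emptyset .
\end{equation}

\emph{Step 4: decoding.} We claim that $V(S(y))\le\sigma\le V(y)$. The second inequality is trivial for $\sigma=0$. Otherwise, let $l$ be the largest index with $\sigma_l=1$. By \eqref{eq:prefix} and \eqref{eq:digits}, $V(y)$ begins with $\sigma_1,\dots,\sigma_l$, while the remaining digits of $\sigma$ vanish. Thus, $\sigma\le V(y)$.

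Assume that $V(S(y))>\sigma$, and let $l$ be the first position at which these two strings differ. Then $\sigma_l=0$, and $V(S(y))$ begins with $\sigma_1,\dots,\sigma_{l-1},1$. By \eqref{eq:prefix}, this contradicts the first implication in \eqref{eq:digits}. The claim follows, and $y$ solves \textsc{LocalOpt}.
\end{proof}

Together with Lemma~\ref{lem:MPCC}, this has a consequence for MPCCs.

\begin{corollary}\label{cor:MPCC}
Computing an M-stationary point of \eqref{eq:MPCC} with a strongly convex quadratic objective is PLS-hard.
\end{corollary}

\begin{remark}
The programs in Corollary~\ref{cor:MPCC} satisfy the constraint qualification and the second-order condition of \cite{HMW} at every M-stationary point, so the Newton method from that paper converges locally in one step. Still, no globalization of it can always find an M-stationary point in polynomial time, unless all of PLS can be solved in polynomial time. In contrast, the C-stationary points in Lemma~\ref{lem:MPCC} correspond to the KKT points for maximizing $\frac12s^\top Ws-b^\top s$ over $[0,1]^p$. Finding one of these is in $\mathrm{CLS}=\mathrm{PPAD}\cap\mathrm{PLS}$, see \cite{FGHS1,FGHS2}.
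\end{remark}

\section{Application to weighted clustering}\label{sec:weighted}

To realize \eqref{eq:DE} by two clusters, we place one light point for each variable near the bisector of two heavy centers. The main task is to exclude stable clusterings whose centroids are somewhere else. For this, we use a ladder of points on a ray, along which the second centroid is drawn to its intended position.

\begin{theorem}\label{thm:kmeans}
For every fixed $k\ge2$, finding a stable clustering for \eqref{eq:KM} with binary encoded weights is PLS-complete.
\end{theorem}

\begin{proof}
Membership was shown in Section~\ref{sec:prelim}. We first reduce \eqref{eq:DE} to the case $k=2$. After scaling, all entries of $W$ and $b$ are integer multiples of $p+2$.

\emph{Step 1: the instance.} Gaussian elimination writes $W$ as a sum of $p$ matrices $\delta\,hh^\top$ with rational vectors $h$ and positive rationals $\delta$. If $\delta=\delta_1/\delta_2$ with positive integers $\delta_1,\delta_2$, then $\delta=\delta_1\delta_2/\delta_2^2$, and each power of two in the binary expansion of $\delta_1\delta_2$ is a square or a sum of two equal squares. In this way, we obtain in polynomial time rational vectors $v_1,\dots,v_p$ with $v_i^\top v_j=W_{ij}$. They are linearly independent. Our points have one additional leading coordinate.

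Let $\rho$ be the maximum of $p$ and of all numbers $\abs{b_i}$ and $W_{ii}+2$. Let $\bar r$ be the least integer with $L:=(3/2)^{\bar r}\ge8\rho^2$, so that $L\le12\rho^2$. The \emph{ladder} consists of the points
\[
a_r:=(3/2)^re_1\quad\text{with weights}\quad400\rho^4\,16^{\bar r-r}\qquad(r=0,\dots,\bar r).
\]
Since $\sum_{j\ge0}(3/32)^j\le9/8$, the centroid of any set of ladder points with least index $r$ lies on the segment from $a_r$ to $\frac98a_r$. Let $\Gamma\ge400\rho^4$ be the weight of the whole ladder and $\alpha e_1$ its centroid, where $1\le\alpha\le9/8$. We add the points
\[
x_i:=\Bigl(\frac\alpha2-\frac{b_i}{\alpha\Gamma},\ v_i\Bigr)\qquad(i=1,\dots,p)
\]
with weight $1$, and the origin with weight $\lceil6L^2\Gamma^2\rceil$. All points are distinct and have norm at most $L$, and the instance has polynomial size. The first coordinate of $x_i$ lies in $[\frac14,1]$, and that of $\tilde x_i:=x_i-\alpha e_1$ lies in $[-1,0]$. Both vectors have norm at most $\rho$.

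\emph{Step 2: the position of the ladder.} Let $\{A,B\}$ be a stable clustering with $0\in A$, and put $c:=c(B)$. We have
\[
\norm{c(A)}\le\frac{(\Gamma+p)L}{6L^2\Gamma^2}\le\frac1{3L\Gamma}.
\]
Hence, $\norm{x-c(A)}^2$ and $\norm x^2$ differ by at most $1/\Gamma$ for each data point $x$. With $g(x):=\norm x^2-\norm{x-c}^2=2x^\top c-\norm c^2$, stability yields
\begin{equation}\label{eq:g}
x\in A\ \Rightarrow\ g(x)\le1/\Gamma,\qquad x\in B\ \Rightarrow\ g(x)\ge-1/\Gamma .
\end{equation}
If $B$ contained no ladder point, then $c$ would be a convex combination of the $x_i$. This would give $g(a_{\bar r})\ge L/2-\rho^2>1/\Gamma$, in contradiction to $a_{\bar r}\in A$.

Thus, there is a least index $r$ with $a_r\in B$. Let $\ell:=\norm{a_r}\ge1$. The points $x_i\in B$ shift the centroid of the ladder points in $B$ by at most $2pL/(400\rho^4)\le1/16$. Therefore, $\norm{c-a_r}\le\ell/8+1/16\le3\ell/16$. A ladder point $a$ of index at least $r-1$ has the form $\vartheta a_r$ with $\vartheta\ge2/3$. Since $\abs{\vartheta-1}\le\vartheta-1/3$, we obtain
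\[
\norm{a-c}\le\Bigl(\vartheta-\frac13+\frac3{16}\Bigr)\ell\le\norm a-\frac18 .
\]
Together with $\norm a\ge1$, this gives $g(a)\ge1/8>1/\Gamma$, so $a\in B$. By minimality, $r=0$, and $B$ contains the whole ladder.

\emph{Step 3: the light points.} Let $s_i:=\chi_B(x_i)$. Then
\[
c=\alpha e_1+\tilde c,\qquad\tilde c:=\frac1{\Gamma+\mathbf 1^\top s}\sum_js_j\tilde x_j .
\]
Using $2\alpha\,x_i^\top e_1-\alpha^2=-2b_i/\Gamma$, we find
\[
\frac\Gamma2\,g(x_i)=-b_i+\frac{\Gamma}{\Gamma+\mathbf 1^\top s}\sum_js_j\,\tilde x_i^\top\tilde x_j-\frac\Gamma2\norm{\tilde c}^2 .
\]
Replacing the factor in front of the sum by $1$ changes the right-hand side by at most $p^2\rho^2/\Gamma\le1/400$. The modulus of the last term obeys the same bound. Furthermore, $\abs{\tilde x_i^\top\tilde x_j-W_{ij}}\le1$. Hence,
\[
\Bigl|\frac\Gamma2\,g(x_i)-(Ws-b)_i\Bigr|\le p+\frac12 .
\]
By \eqref{eq:g}, we get $(Ws-b)_i\le p+1$ if $s_i=0$, and $(Ws-b)_i\ge-(p+1)$ if $s_i=1$. As $(Ws-b)_i$ is a multiple of $p+2$, the vector $s$ solves \eqref{eq:DE}. Theorem~\ref{thm:DE} gives the claim for $k=2$.

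\emph{Step 4: more clusters.} Consider an instance with $k$ clusters whose points have norm at most $L$. Add the point $10Le_1$ with weight $w(X)$, and take a stable clustering of the new instance into $k+1$ clusters. The centroid of the cluster of the new point has norm at least $9L/2$, while all other centroids have norm at most $L$. Each old point is thus at distance at least $7L/2$ from the former centroid and at most $2L$ from the others. Hence, the new point is alone in its cluster, and the other $k$ clusters form a stable clustering of the old instance. Induction on $k$ completes the proof.
\end{proof}

\section{A polynomial algorithm for unweighted data}\label{sec:algorithm}

The weights in Theorem~\ref{thm:kmeans} are exponentially large, and we now show that hardness depends on this. Let
\[
\omega:=w(X)\big/\min_{x\in X}w(x),
\]
so that $\omega=n$ for unweighted data. Repeated points in an unweighted data set can be combined into one weighted point, and then $\omega$ is at most the original number of points.

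By Lemma~\ref{lem:moves}(c), moving a misplaced point gains little only if the two clusters involved are cheap to merge. In that case, we merge them and use the freed cluster for the most expensive point. Merging and splitting are old heuristics in clustering. They were used to speed up a local search for a different, approximate notion of stability in \cite{MV}.

We initialize by the farthest-first rule of Gonzalez \cite{Gonzalez}. It starts with any point of $X$ and repeatedly selects a point farthest from those already selected, until there are $k$ of them. Each point of $X$ is then assigned to a nearest selected point. The full method is Algorithm~\ref{alg:main}.

\begin{algorithm}[ht]
\KwData{points $X$, weights $w$, number of clusters $k\le n$}
Compute a clustering $\cA$ by the farthest-first rule\;
\While{there are distinct $A,B\in\cA$ and $x\in A$ with $\norm{x-c(B)}\le\norm{x-c(A)}$}{
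 \eIf{$\Delta(A,B)>\Phi(\cA)/(2n)$}{
  Move $x$ from $A$ to $B$\;
 }{
  Merge $A$ and $B$\;
  In the resulting partition, find a set $A'$ and $x'\in A'$ maximizing $w(x')\norm{x'-c(A')}^2$\;
  Split $A'$ into $A'\setminus\{x'\}$ and $\{x'\}$\;
 }
}
\caption{Computation of a strictly stable clustering.}\label{alg:main}
\end{algorithm}

\begin{theorem}\label{thm:algorithm}
Algorithm~\ref{alg:main} is well defined and returns a strictly stable clustering after at most $\frac12n\omega^2\ln(2\omega)$ iterations. For unweighted data, it is strongly polynomial and needs $O(n^4kd\log n)$ arithmetic operations.
\end{theorem}

\begin{proof}
For $k=n$, the initial clustering consists of singletons and is strictly stable. Let $k<n$. Then $\omega\ge2$, and every partition into at most $k$ sets has positive cost. We show that an iteration turns a clustering of cost $\Phi$ into a clustering of cost at most
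\begin{equation}\label{eq:contraction}
\Bigl(1-\frac2{n\omega^2}\Bigr)\Phi .
\end{equation}
In the first branch, we have $c(A)\ne c(B)$. By Lemma~\ref{lem:moves}(c), no cluster becomes empty, and the cost decreases by at least $4\Delta(A,B)/\omega^2\ge2\Phi/(n\omega^2)$.

In the second branch, Lemma~\ref{lem:moves}(a) shows that the cost after merging is $\Phi'\le(1+\frac1{2n})\Phi$. The point $x'$ contributes at least $\Phi'/n>0$ to it, so $A'\ne\{x'\}$. By Lemma~\ref{lem:moves}(b), splitting gives $k$ nonempty clusters of cost at most
\[
\Bigl(1-\frac1n\Bigr)\Phi'\le\Bigl(1-\frac1{2n}\Bigr)\Phi .
\]
Since $\omega\ge2$, the bound \eqref{eq:contraction} holds in both branches.

Let $\delta>0$ be the largest distance from a point of $X$ to the set of the $k$ initially selected points. The initial cost is at most $w(X)\delta^2$. The selected points and a point attaining $\delta$ are $k+1$ points with mutual distances at least $\delta$. Every clustering puts two of them into one cluster and, thus, has cost at least $\frac12\delta^2\min_xw(x)$. Hence, the cost cannot fall by more than the factor $2\omega$ in total, and \eqref{eq:contraction} gives the bound on the number of iterations. The stopping criterion is strict stability.

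The initialization and each iteration take $O(nkd)$ operations, with all distances compared through their squares. Centroids and costs can be recomputed from the input in each iteration, so all numbers have polynomial size.
\end{proof}

\begin{remark}
Theorem~\ref{thm:algorithm} is compatible with the lower bounds quoted in the introduction. The results of \cite{AV,RW,Vattani} concern the run of Lloyd's method from a prescribed initialization, which Algorithm~\ref{alg:main} does not follow. The result of \cite{MMRS} requires that no single move improves $\Phi$, however slightly. We only move points which violate strict stability, and for those Lemma~\ref{lem:moves}(c) bounds the gain from below.
\end{remark}

\section{Conclusion and outlook}\label{sec:conclusion}

A fixed point of Lloyd's method with nonempty clusters can be found in polynomial time if the weights are absent or written in unary, see Theorem~\ref{thm:algorithm}. The same task is PLS-complete if they are written in binary, see Theorem~\ref{thm:kmeans}. The hardness comes from a system of discontinuous equations with a positive definite matrix, which is also the M-stationarity system of a strongly convex quadratic MPCC.

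Our reduction needs a dimension that grows with the instance. The weighted problem in fixed dimension, with $k$ as part of the input, is therefore not covered. We also have not shown that the reduction is tight in the sense of \cite{SY}, so we draw no conclusion on the number of Lloyd iterations for two clusters. Finally, we do not know whether the iteration bound in Theorem~\ref{thm:algorithm} is sharp.

\end{document}
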